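\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\A}{{\mathbb{A}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\CH}{{\mathbb{CH}}}
\newcommand{\RH}{{\mathbb{RH}}}
\newcommand{\UU}{{\mathrm{U}}}
\newcommand{\OO}{{\mathrm{O}}}
\newcommand{\SO}{{\mathrm{SO}}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\newcommand{\GL}{{\mathrm{GL}}}

\begin{document}
\title[Totally Real Cycles on Complex Hyperbolic Manifolds]
{Totally Real Cycles on\\ Complex Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11F75; Secondary 11F27, 22E40, 53C35, 53C65.}
\keywords{Ball quotient, totally geodesic cycle, theta correspondence.}
\begin{abstract}
We study the closed congruence quotients of complex hyperbolic $n$-space defined by Hermitian forms. In every degree less than $n/2$, we show that their totally real, totally geodesic cycles span all of the rational homology annihilated by the K\"ahler class.
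\end{abstract}
\maketitle

\section{Introduction}
Suppose $F\neq\Q$ is a totally real number field and $E$ is a totally imaginary quadratic extension of~$F$. Suppose $W$ is a Hermitian space over $E$ that has signature $(n,1)$ at one real place $v_0$ of $F$ and is positive definite at the others. A torsion-free congruence subgroup $\Gamma$ of the unitary group of $W$ gives a closed K\"ahler manifold
\[X=\Gamma\backslash\CH^n,\]
known as a {\em congruence ball quotient of simplest type}. Write $\omega$ for its K\"ahler form. By a {\em real $k$-cycle\/} in $X$ we shall mean a totally geodesic immersion $C\to X$ of a closed oriented $k$-manifold on which $\omega$ vanishes. Such a cycle is covered by a totally real copy of $\RH^k$ in~$\CH^n$.

A class $\alpha\in H^k(X,\C)$ has a period $\int_C\alpha$ over each real $k$-cycle. All of these periods vanish if $\alpha$ is a multiple of the K\"ahler class. Our purpose is to show that, in degrees below $n/2$, nothing else is missed.

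\begin{theorem}\label{main}
Let $X$ be a congruence ball quotient of simplest type and complex dimension~$n$, and let $1\leq k<n/2$. A class in $H^k(X,\C)$ whose periods over all real $k$-cycles vanish lies in $[\omega]\smile H^{k-2}(X,\C)$. Equivalently, the real $k$-cycles span the kernel of
\[[\omega]\frown{}:H_k(X,\Q)\longrightarrow H_{k-2}(X,\R).\]
\end{theorem}

The two statements are dual to one another, $[\omega]$ being proportional to the rational class~$c_1(X)$. Since $X$ contains a closed totally geodesic complex curve, and this has non-zero K\"ahler area, the case $k=2$ has the following consequence.

\begin{corollary}
If $n\geq5$, then $H_2(X,\Q)$ is spanned by closed immersed totally geodesic surfaces. One complex curve, together with the totally real surfaces, is enough.
\end{corollary}

For $k=1$, Theorem~\ref{main} says only that closed geodesics generate the first homology. For cycles of higher dimension, the basic generation theorems are due to Bergeron, Millson, and M{\oe}glin. In~\cite{bmm1} they show that totally geodesic cycles of codimension $k$ span the $k$th cohomology of a compact congruence real hyperbolic $n$-manifold of simplest type when $k<n/3$. In~\cite{bmm2} they prove the Hodge conjecture for ball quotients of simplest type away from the middle degrees. The cycles in the latter work are complex, and therefore have zero periods against all classes of type $(p,q)$ with $p\neq q$. Totally real submanifolds were used by Raghunathan and Venkataramana~\cite{rv} to produce cohomology by restricting holomorphic one-forms, and Bergeron and Clozel~\cite{bc} proved that {\em holomorphic\/} classes of degree at most $n/2$ are detected by their restrictions to real cycles of dimension~$n$. Theorem~\ref{main} treats primitive classes of every Hodge type and detects them on cycles of the least possible dimension. We know of no earlier result of this kind for $k\geq2$. The degrees $n/2\leq k\leq n$ are not settled here.

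The proof passes through real cycles of dimension~$2k+1$. We first show, by the averaging method of Burger and Sarnak~\cite{bs} (applied to cohomology in~\cite{hl,bc}, and with finite places in~\cite{cu}), that a definite proportion of a primitive harmonic form remains harmonic upon restriction. Next we show that, at an auxiliary prime, the representation generated by the form becomes tempered on the orthogonal subgroup. This forces some constituent of the restricted class to have an $L$-function that does not vanish at~$1$. The Rallis inner product formula and the theta series of Kudla and Millson~\cite{km} then supply a non-zero period. Two of the results we quote, namely the spectral gap of~\cite{bc} and the existence of Arthur parameters in~\cite{bmm1}, rest on Arthur's endoscopic classification~\cite{arthur}. Our theorems share that dependence.

\section{Isotropic frames}
Throughout, $k\geq1$ and $2k\leq d\leq n$. Let us realise $\CH^n$ as the unit ball in $\C^n$ with coordinates $z_j=x_j+iy_j$ for $0\leq j\leq n-1$ and metric
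\begin{equation}\label{metric}
\frac{|dz|^2}{1-s}+\frac{|\sum\bar z_j\,dz_j|^2}{(1-s)^2},\qquad\mbox{where }s=|z|^2.
\end{equation}
The real points of the span of the first $d$ coordinate axes form a copy of $\RH^d$ with curvature~$-1$, preserved by $\OO(d,1)\subset\UU(n,1)$. Let $e_j=\partial/\partial x_j$ at the origin~$o$, and let $a_t\in\SO_0(d,1)$ be translation through distance $t$ in the direction~$e_0$. Then
\begin{equation}\label{transport}
a_to=(\tanh t,0,\ldots,0)\quad\mbox{and}\quad
(a_t)_*e_j=\frac{1}{\cosh t}\frac{\partial}{\partial x_j}\enskip\mbox{for }j\geq1.
\end{equation}
To a $k$-form $\alpha$ on $\CH^n$ we attach the function
\[\hat\alpha(g)=(g^*\alpha)_o(e_1,\ldots,e_k)\]
on~$\UU(n,1)$. The same formula attaches a function on $\OO(d,1)$ to a $k$-form on~$\RH^d$, and the two constructions are compatible with restriction.

The following classical fact is the case of differential forms of~\cite[Proposition~1]{eg}.

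\begin{lemma}\label{isotropic}
If $\alpha$ is primitive and $\hat\alpha=0$, then $\alpha=0$.
\end{lemma}
\begin{proof}
The group $\UU(n)$ is transitive on orthonormal $k$-frames spanning isotropic subspaces, so $\alpha$ vanishes on every isotropic $k$-plane. At any one point, the primitive $k$-forms constitute an irreducible representation of $\Sp(2n,\R)$. Those vanishing on all isotropic $k$-planes form an invariant subspace. It does not contain $dx_1\wedge\cdots\wedge dx_k$ and is therefore zero.
\end{proof}

\section{Correlations along geodesics}
Write $R_t$ for right translation by~$a_t$. We shall compare the behaviour of $\langle R_t\hat\alpha,\hat\alpha\rangle$ as $t\to\infty$ on complex and on real hyperbolic manifolds. In both cases the computation is local, for the following reason. Let $U$ be the stabiliser of~$o$. By invariance of Haar measure, the inner product is the integral over $g$ of
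\begin{equation}\label{mean}
\int_U\hat\alpha(g\kappa a_t)\,\overline{\hat\alpha(g\kappa)}\,d\kappa.
\end{equation}
Translating the form, we may take $g=1$. The second factor is then a matrix coefficient of the $U$-module generated by~$\alpha_o$. By Schur orthogonality, we may replace $\alpha$ in (\ref{mean}) by its isotypic part $\alpha'$ for the constituents of any module containing~$\alpha_o$. Hence, if we always have
\begin{equation}\label{profile}
\hat\alpha'(\kappa a_t)=c(t)\,\hat\alpha(\kappa)\quad\mbox{for }\kappa\in U,
\end{equation}
then $\langle R_t\hat\alpha,\hat\alpha\rangle=c(t)\|\hat\alpha\|^2$.

\subsection{The complex case}
\begin{proposition}\label{complex}
Suppose $\alpha$ is a primitive harmonic $k$-form on a closed manifold $\Gamma\backslash\CH^n$. Then, in $L^2(\Gamma\backslash\UU(n,1))$,
\[\langle R_t\hat\alpha,\hat\alpha\rangle\geq(\cosh t)^{-k}\|\hat\alpha\|^2.\]
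\end{proposition}
\begin{proof}
The components of $\alpha$ of type $(p,q)$ are closed, primitive, and real-analytic. Multiplication of $z_1,\ldots,z_{n-1}$ by $e^{i\theta}$ commutes with $a_t$ and acts on the corresponding functions by the distinct characters $e^{i(p-q)\theta}$. There are therefore no cross terms, and we may suppose that $\alpha$ has pure type~$(p,q)$. We shall establish (\ref{profile}) with
\begin{equation}\label{hypergeometric}
c(t)=(\cosh t)^{-k}\,{}_2F_1(p,q;n+2;\tanh^2t).
\end{equation}
This is enough, because the hypergeometric series has constant term $1$ and non-negative coefficients.

Let $\Lambda_0^{p,q}$ be the irreducible $\UU(n)$-module of primitive $(p,q)$-forms at~$o$, whose elements we regard as forms with constant coefficients. Consider an equivariant map $u\mapsto\alpha_u$ from $\Lambda_0^{p,q}$ to the closed primitive real-analytic $(p,q)$-forms on the ball. If $q=0$, then $\alpha_u$ is holomorphic and the action of the centre of $\UU(n)$ shows that it has constant coefficients. In this case (\ref{hypergeometric}) follows from~(\ref{transport}). The case $p=0$ is conjugate to this one.

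Now suppose $p,q\geq1$ and let $Z=\sum z_j\partial/\partial z_j$. As $\partial\alpha_u=\bar\partial\alpha_u=0$, Cartan's formula gives
\[{\mathcal L}_Z{\mathcal L}_{\bar Z}\alpha_u=\partial\bar\partial\,\iota_{\bar Z}\iota_Z\alpha_u.\]
Both Lie derivatives are invertible on Taylor series of $(p,q)$-forms. Hence $\alpha_u=\partial\bar\partial\psi_u$ at the level of Taylor series, where $\psi_u$ is equivariant, has type $(p-1,q-1)$, and is annihilated by $\iota_Z$ and~$\iota_{\bar Z}$. Under $\UU(n-1)$, the module $\Lambda_0^{p,q}$ splits into the primitive forms on $\C^{n-1}$ of types $(p,q)$, $(p-1,q)$, $(p,q-1)$, and $(p-1,q-1)$. Only the last of these occurs among the $(p-1,q-1)$-forms on $\C^{n-1}$, and it occurs once. Consequently $\psi_u=h(s)w$, where $w=\iota_{\bar Z}\iota_Zu$ and $h$ is a power series. Using $\bar\partial w=q\,\iota_Zu$ and $\partial w=-p\,\iota_{\bar Z}u$, we obtain
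\begin{equation}\label{expanded}
\begin{split}
\alpha_u={}&pq\,h\,u+h''\,\partial s\wedge\bar\partial s\wedge w\\
&+h'\big(q\,\partial s\wedge\iota_Zu+p\,\bar\partial s\wedge\iota_{\bar Z}u+\partial\bar\partial s\wedge w\big).
\end{split}
\end{equation}

To determine~$h$, put
\[\textstyle\Theta=dz_0\wedge d\bar z_0,\qquad\Omega=\sum_{j\geq1}dz_j\wedge d\bar z_j,\qquad N=n+1-k,\]
and take $u=(\Theta-\Omega/N)\wedge v$, where $v\neq0$ is a primitive $(p-1,q-1)$-form in $z_1,\ldots,z_{n-1}$. This $u$ is primitive. At the point $(\sqrt s,0,\ldots,0)$ we have $w=sv$, and so
\[\alpha_u=\big(pq\,h+(k+1)sh'+s^2h''\big)\,\Theta\wedge v+\big(sh'-pq\,h/N\big)\,\Omega\wedge v.\]
At this point, contraction with the K\"ahler form of (\ref{metric}) sends $\Theta\wedge v$ and $\Omega\wedge v$ to $(1-s)^2v$ and $(1-s)Nv$, up to a common constant. Primitivity of $\alpha_u$ therefore reads
\[s(1-s)h''+\big(n+2-(p+q+1)s\big)h'-pq\,h=0,\]
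whence $h(s)=h(0)\,{}_2F_1(p,q;n+2;s)$. Finally, the forms $\partial s$, $\bar\partial s$, and $\partial\bar\partial s$ all vanish on the span of $(a_t)_*e_1,\ldots,(a_t)_*e_k$. For any~$u$, only the first term of (\ref{expanded}) contributes to $\hat\alpha_u(a_t)$, and (\ref{hypergeometric}) follows from~(\ref{transport}).
\end{proof}

\subsection{The real case}
\begin{proposition}\label{real}
Given $\epsilon>0$, there are positive constants $C$ and $\delta$, depending only on $d$, $k$, and~$\epsilon$, with the following property. Suppose $Y$ is a closed oriented hyperbolic $d$-manifold on which the non-zero eigenvalues of the Laplacian on $(k-1)$-forms are at least~$\epsilon$. If $\beta$ is a closed $k$-form on $Y$ with harmonic part~$\beta^0$, then
\[(\sinh t)^k\,|\langle R_t\hat\beta,\hat\beta\rangle|\leq C\|\hat\beta^0\|^2+Ce^{-\delta t}\|\hat\beta\|^2\quad\mbox{for }t\geq2.\]
\end{proposition}
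\begin{proof}
Expand $\beta$ in eigenforms. These are closed, and each eigenvalue $\lambda$ is zero or at least~$\epsilon$. By Kuga's lemma, the associated functions lie in distinct eigenspaces of the Casimir operator, which are preserved by~$R_t$. It is therefore enough to treat a single non-zero closed eigenform.

Use polar coordinates on~$\RH^d$. For a constant $k$-form $u$ on~$\R^d$, let $\sigma_u$ be its contraction with the position vector, restricted to~$S^{d-1}$. This form is coclosed and satisfies $d\sigma_u=k\,u|_{S^{d-1}}$ and $\Delta\sigma_u=k(d-k)\sigma_u$. As branching from $\SO(d)$ to $\SO(d-1)$ is free of multiplicities, the $\sigma_u$ exhaust the $(k-1)$-forms on the sphere whose $\SO(d)$-types occur in~$\Lambda^k$. Integrating radially, we may thus write the isotypic part of $\beta$ as $\beta'=k^{-1}d\sigma_{u(r)}$. The equation $\Delta\beta'=\lambda\beta'$ says that $u(r)$ solves
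\begin{equation}\label{ode}
f''+b\,(\coth r)f'+\Big(\lambda-\frac{k(d-k)}{\sinh^2r}\Big)f=0,\qquad b=d+1-2k\geq1.
\end{equation}
The exponents at $r=0$ are $k$ and $k-d$. Hence $u(r)=f_\lambda(r)\beta_o$, where $f_\lambda$ is the solution asymptotic to~$r^k$, and (\ref{profile}) holds with $c(t)=f_\lambda(t)/(\sinh t)^k$.

For $r\geq1$, equation (\ref{ode}) has the form
\[f''+bf'+\lambda f=O(e^{-2r})(|f|+|f'|),\]
uniformly in~$\lambda$. It follows that $f_0$ is bounded. For $\lambda\geq\epsilon$, set
\[{\mathcal E}=(f_\lambda')^2+\lambda f_\lambda^2+\mu f_\lambda f_\lambda',\qquad\mbox{where }\mu=\min(1,\sqrt\epsilon,\epsilon/b^2).\]
This is comparable to $(f_\lambda')^2+\lambda f_\lambda^2$, and differentiation gives
\[{\mathcal E}'\leq-\tfrac12(f_\lambda')^2-\tfrac12\mu\lambda f_\lambda^2+O(e^{-2r}){\mathcal E}\leq\big(-2\delta+O(e^{-2r})\big){\mathcal E}\]
for some $\delta>0$ independent of~$\lambda$. The Cauchy--Schwarz inequality gives $|c(t)|\leq1$, so $f_\lambda$ is uniformly bounded on~$[1,2]$. By the mean value theorem, ${\mathcal E}=O(\lambda)$ at some point of this interval. Thus $\lambda f_\lambda(t)^2=O(\lambda e^{-2\delta t})$ for $t\geq2$, as required.
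\end{proof}

\section{Restriction to real cycles}
Let $\A$ denote the adeles of $F$ and $\A_f$ the finite adeles. Put $G=\UU(W)$ and write $[G]$ for the compact space $G(F)\backslash G(\A)$ with its invariant probability measure. Let $K_\infty$ be the stabiliser of $o$ in $G(F\otimes\R)$. For small compact open subgroups $K\subset G(\A_f)$, the manifolds $[G]/K_\infty K$ are finite unions of ball quotients, and a finite cover of $X$ occurs as a component of one of them. A form on any of these manifolds will be called a {\em form for~$G$}. The group $G(\A_f)$ acts on such forms, and each of them defines a function $\hat\alpha$ on~$[G]$.

Choose an orthogonal basis of~$W$. Let $V$ be the $F$-span of $d+1$ of its members, including the one that is negative at~$v_0$. Then $V$ is an anisotropic quadratic space and $H=\OO(V)$ is a subgroup of~$G$. Let $L_\infty$ be the stabiliser of $o$ in $H(F\otimes\R)$ and $L_\infty^0$ its identity component. For small compact open $L\subset H(\A_f)$, the manifold $[H]/L_\infty^0L$ is a finite union of closed oriented congruence hyperbolic $d$-manifolds, and we speak likewise of {\em forms for~$H$}. Bergeron and Clozel~\cite{bc} proved that, on all these manifolds, the non-zero eigenvalues of the Laplacian in degrees at most $d/2-1$ have a common positive lower bound. Proposition~\ref{real} therefore applies to them all with the same constants $C$ and~$\delta$.

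For $g\in G(\A_f)$, the map $h\mapsto hg$ immerses each component of $[H]/L_\infty^0L$ as a real $d$-cycle, provided $L$ is small enough. Given a form $\alpha$ for~$G$, let $\beta_g$ denote its pull-back by this map, so that
\[\hat\beta_g(h)=\hat\alpha(hg).\]

Let $\Sigma$ be a finite set of finite places, possibly empty, and let $G^\Sigma$ be the subgroup of $G(\A_f)$ with trivial components in~$\Sigma$. The equidistribution behind~\cite{bs} may be stated as follows.

\begin{lemma}\label{averaging}
Suppose $\Phi$ is a continuous real function on $[G]$, invariant under a compact open subgroup $K\subset G^\Sigma$. If $\int_{[H]}\Phi(hg)\,dh\leq0$ for every $g\in G^\Sigma$, then $\int_{[G]}\Phi\leq0$.
\end{lemma}
\begin{proof}
For $g\in G^\Sigma$, put $S_g\Phi(x)=\int_K\Phi(x\kappa g)\,d\kappa$. These operators preserve the hypothesis and the integral over~$[G]$. They also commute with right translation at the infinite places and at~$\Sigma$. By the Arzel\`a--Ascoli theorem, the smallest closed convex set containing $\Phi$ and stable under all the $S_g$ is compact. Let $\Phi_0$ be a member of this set whose maximum is least.

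By weak approximation, every orbit of $G^\Sigma$ in $[G]$ is dense. If $\Phi_0$ were not constant, we could therefore find $g_1,\ldots,g_m$ such that every $x$ satisfies $\Phi_0(xg_i)<\max\Phi_0$ for some~$i$. The mean of the $S_{g_i}\Phi_0$ would then have a smaller maximum. Thus $\Phi_0$ is a constant, which is at most zero and equals $\int_{[G]}\Phi$.
\end{proof}

\begin{proposition}\label{survival}
Let $\alpha$ be a primitive harmonic $k$-form for~$G$. Let $T$ be right convolution with a compactly supported measure on $\prod_{v\in\Sigma}H(F_v)$. If the harmonic parts $\beta_g^0$ satisfy
\[\|\hat\beta_g^0\|\leq\|T\hat\beta_g\|\quad\mbox{for all }g\in G^\Sigma,\]
then $\|\hat\alpha\|^2\leq C\|T\hat\alpha\|^2$.
\end{proposition}
\begin{proof}
Both $T$ and $R_t$ commute with $G^\Sigma$ and with restriction to~$[H]$. By Proposition~\ref{real}, for $t\geq2$ the function
\[\Phi=(\sinh t)^k\,\mathrm{Re}\big(R_t\hat\alpha\cdot\overline{\hat\alpha}\big)-C|T\hat\alpha|^2-Ce^{-\delta t}|\hat\alpha|^2\]
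satisfies the hypothesis of Lemma~\ref{averaging}. That lemma and Proposition~\ref{complex} give
\[(\tanh t)^k\|\hat\alpha\|^2\leq C\|T\hat\alpha\|^2+Ce^{-\delta t}\|\hat\alpha\|^2.\]
Now let $t\to\infty$.
\end{proof}

The choice $T=0$ already extends the restriction theorem of~\cite{bc} to all Hodge types.

\begin{theorem}
Suppose $2\leq2k\leq d\leq n$. A class in $H^k(X,\C)$ pulls back to zero on every real $d$-cycle if and only if it lies in $[\omega]\smile H^{k-2}(X,\C)$.
\end{theorem}
\begin{proof}
Multiples of $\omega$ vanish on real cycles. By the Lefschetz decomposition, it remains to consider a primitive harmonic form that is exact on every real $d$-cycle. Lift it to a component of $[G]/K_\infty K$ and extend it by zero to obtain a form $\alpha$ for~$G$. Every $\beta_g^0$ vanishes, so $\hat\alpha=0$ by Proposition~\ref{survival} and $\alpha=0$ by Lemma~\ref{isotropic}.
\end{proof}

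\section{An auxiliary prime}
From now on, $k<n/2$ and $d=2k+1$. Let us call an odd prime $\ell$ {\em suitable\/} if it splits completely in $E$ and if, at every place $v\mid\ell$, the chosen basis vectors have unit norm and $V$ is split. There are infinitely many suitable primes. For such a prime, put
\[H_\ell=\prod_{v\mid\ell}\SO(V)(F_v).\]
Each factor is a split $\SO(2k+2)$ over $\Q_\ell$, embedded in $G(F_v)=\GL(n+1,\Q_\ell)$ by the sum of its standard representation and a trivial one.

\begin{proposition}\label{tempered}
Suppose $\pi$ is an irreducible automorphic representation of $G(\A)$ that contributes a primitive harmonic $k$-form. For all but finitely many suitable primes~$\ell$, the restriction of $\bigotimes_{v\mid\ell}\pi_v$ to $H_\ell$ is tempered.
\end{proposition}
\begin{proof}
By base change~\cite{labesse} and the description of the discrete spectrum of $\GL(m)$ in~\cite{mw} (see also~\cite{bmm2}), there are unitary cuspidal representations $\tau_j$ of $\GL(m_j,\A_E)$ and positive integers $b_j$, with $\sum m_jb_j=n+1$, such that the base change of $\pi$ has at almost all places the Satake parameter of
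\begin{equation}\label{parameter}
\mathop{\boxplus}_j\big(\tau_j|\cdot|^{(b_j-1)/2}\boxplus\tau_j|\cdot|^{(b_j-3)/2}\boxplus\cdots\boxplus\tau_j|\cdot|^{(1-b_j)/2}\big).
\end{equation}

We claim that $b_j\leq n+1-k$ for all~$j$. Suppose that $b_1$ is larger. Then $b_1>(n+1)/2$, so $\tau_1$ is a character and all other $b_j$ are less than~$b_1$. Cuspidal $L$-functions have no zeros with $\mathrm{Re}\,s\geq1$~\cite{js1,js2}, and so the partial $L$-function of $\pi\times\tau_1^{-1}$ has its rightmost pole at $(b_1+1)/2$. Such a pole implies that a twist of $\pi$ by a character has a non-zero theta lift to a unitary group in $e=n+1-b_1$ variables~\cite{yamana,bmm2}. In the Fock model of this dual pair at~$v_0$, the group $\UU(n)$ acts, up to a character, on polynomials in $e$ vectors and covectors. Every highest weight that occurs therefore has at least $n-e$ equal entries. But $\pi_{v_0}$ contains a type $\Lambda_0^{p,q}$ with $p+q=k$, whose highest weight has at most $n-k$ equal entries. As $e<k$, this is a contradiction.

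Now let $v\mid\ell$ be a place at which $\pi_v$ is unramified and (\ref{parameter}) is valid. Write the absolute values of its Satake eigenvalues as $\ell^{\nu_i/2}$ with $\nu_1\geq\cdots\geq\nu_{n+1}$, and let $[b]$ denote the string $\{b-1,b-3,\ldots,1-b\}$. By unitarity and the Jacquet--Shalika bound~\cite{js2}, the multiset of the $\nu_i$ is a union of
\begin{itemize}
\item strings $[b]$ with $b\leq n+1-k$,
\item pairs $([b]+x)\cup([b]-x)$ with $0<x<1$ and $b\leq(n+1)/2$.
\end{itemize}
In the second case $b+1\leq n+1-k$, because $n\geq2k+1$. For a convex function~$\phi$, put $S(b)=\sum_{y\in[b]}\phi(y)$. The identity
\[([b]+1)\cup([b]-1)=[b+1]\cup[b-1]\]
shows that $S$ is convex in $b$, and that a pair contributes at most $S(b+1)+S(b-1)$ to $\sum\phi(\nu_i)$. Any partition of $n+1$ into parts of size at most $n+1-k$ is dominated by $(n+1-k,k)$. Since $S(0)=0$, it follows that
\[\textstyle\sum_i\phi(\nu_i)\leq S(n+1-k)+S(k).\]
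In other words, the $\nu_i$ are majorised by $[n+1-k]\cup[k]$. The $i$th largest member of this multiset is at most $n+1-k-i$, because its two strings descend in steps of two from $n-k$ and from $k-1\leq n-k-1$. Hence
\begin{equation}\label{majorised}
\sum_{i\leq j}\nu_i\leq\sum_{i\leq j}(n+1-k-i)\quad\mbox{for }1\leq j\leq k+1.
\end{equation}

Each double coset in the Cartan decomposition of $\SO(V)(F_v)$ has a representative whose eigenvalues on $V$ are $\ell^{\pm t_i}$ with $t_1\geq\cdots\geq t_{k+1}\geq0$. By the standard bound for spherical functions on $\GL(n+1)$, a smooth matrix coefficient of $\pi_v$ is bounded on this double coset by a polynomial in $t$ times
\[\ell^{\,\sum_it_i(\nu_i-(n+2-2i))}\leq\ell^{-\sum_i(k+1-i)t_i}.\]
Here we have used (\ref{majorised}) and summation by parts. The volume of the double coset is comparable to $\ell^{\,2\sum_i(k+1-i)t_i}$. The matrix coefficients therefore lie in $L^{2+\epsilon}(\SO(V)(F_v))$ for every $\epsilon>0$, which implies temperedness~\cite{chh}.
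\end{proof}

\section{Periods in dimension $2k+1$}
Fix a suitable prime $\ell$ and let ${\mathcal H}$ be the spherical Hecke algebra of~$H_\ell$. We shall say that a character of ${\mathcal H}$ is {\em moderate\/} if, at every $v\mid\ell$, its $2k+2$ Satake eigenvalues $c$ satisfy
\[\ell^{-1/2}<|c|<\ell^{1/2}.\]
The object of this section is the following.

\begin{proposition}\label{periods}
Suppose $\beta$ is a non-zero harmonic $k$-form for $H$ that is spherical at $\ell$ and is an eigenvector of ${\mathcal H}$ with moderate character. Then $\beta$ has a non-zero period over some closed oriented immersed totally geodesic $k$-manifold.
\end{proposition}

We shall prove this by lifting to $\Sp(2k+2)$. The use of the inner product formula to produce cohomology goes back to Li~\cite{li}, and for $k=1$ the lift in question is the one studied in~\cite{hst}.

First we recall the representations that carry harmonic $k$-forms~\cite{bw}. There is just one irreducible unitary representation of $\SO_0(d,1)$ with cohomology in degree~$k$. It is realised on the exact $k$-forms on $S^{d-1}$, and so extends to $\OO(d,1)$. Let $\chi_+$ and $\chi_-$ be the characters of $\OO(d,1)$ that restrict to the determinants of the two factors of $\OO(d)\times\OO(1)$. One extension, which we call~$\rho$, has the types
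\begin{equation}\label{types}
(j,1^{k-1})\otimes\chi_-^{\,j-1}\quad\mbox{for }j\geq1,
\end{equation}
each occurring once, where representations of $\OO(d)$ are labelled by Young diagrams. The other three extensions are its twists by characters.

Let $\sigma\subset L^2([H])$ be an irreducible constituent of the representation generated by~$\hat\beta$. Then $\sigma_{v_0}$ is a twist of $\rho$, and at the other real places $\sigma_v$ is trivial or the determinant. At the places over $\ell$ it has the Satake eigenvalues of~$\beta$. It is cuspidal, since $V$ is anisotropic.

\subsection{The $L$-function}
\begin{lemma}\label{nonvanishing}
For every character $\chi$ of $F^\times\backslash\A^\times$ with $\chi^2=1$, the partial standard $L$-function $L^S(s,\sigma\times\chi)$ does not vanish at $s=1$, once $S$ is large enough.
\end{lemma}
\begin{proof}
By Arthur's theory, in the form given in~\cite[\S3]{bmm1}, the Satake parameters of $\sigma$ are described at almost all places by an expression~(\ref{parameter}). The $\tau_j$ are now unitary cuspidal representations of $\GL(m_j,\A)$, and $\sum m_jb_j=2k+2$. By~\cite{js1}, it suffices to prove that every $b_j$ equals~$1$.

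The places over $\ell$ might be exceptional, so we compare functional equations. Let $\Pi$ denote the sum~(\ref{parameter}) and let $S$ be a large finite set of places containing those over $\ell$ and~$\infty$. With the local factors of~\cite{lr},
\[\prod_{v\in S}\gamma(s,\sigma_v)=\prod_{v\in S}\gamma(s,\Pi_v).\]
The quotient $\prod_{v\mid\ell}\gamma(s,\sigma_v)/\gamma(s,\Pi_v)$ is rational in $\ell^{-s}$. Any zero or pole of it is repeated along a vertical progression with step $2\pi/\log\ell$. The zeros and poles of the other finite factors lie on finitely many vertical progressions with steps incommensurable with this one, and those of the archimedean factors lie on finitely many horizontal lines. They meet our progression in a finite set. The quotient therefore has no zeros or poles.

Now count zeros in the variable $\ell^{-s}\in\C^\times$. Up to a monomial,
\[\gamma(s,\sigma_v)=\prod_c\frac{1-c\,\ell^{-s}}{1-c\,\ell^{1-s}},\]
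where $c$ runs over the Satake eigenvalues. As these are moderate, there is no cancellation, even between different places over~$\ell$. The product over $v\mid\ell$ thus has $(2k+2)[F:\Q]$ zeros. On the other hand, $\gamma(s,\tau_{j,v})$ is a monomial times at most $m_j$ fractions of the same shape, one for each unramified character in the supercuspidal support. The product of $b_j$ consecutive shifts of such a fraction telescopes, leaving one zero. Hence $2k+2\leq\sum m_j$, and every $b_j$ equals~$1$.
\end{proof}

\subsection{The local lifts}
We let $\OO(V)$ act in the Weil representation by its linear action on Schwartz functions on~$V^r$. For an irreducible representation $\tau$ of $H(F_v)$, let $r(\tau)$ be the least $r$ for which $\tau$ has a non-zero theta lift to $\Sp(2r,F_v)$. It then lifts for all larger~$r$. We need the following facts.
\begin{enumerate}\setlength{\itemsep}{3pt}
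\item[(a)] At every place, $r(\tau)+r(\tau\otimes\det)=2k+2$. This is the conservation relation~\cite{sz}.
\item[(b)] At almost all places, every spherical $\tau$ has $r(\tau)\leq k+1$. This is the unramified correspondence~\cite[Chapter~5]{mvw}.
\item[(c)] If $v$ is finite, $V$ is split at $v$, and $r(\tau)\leq k$, and if $\tau$ is a constituent of a principal series, then one of the $k+1$ inducing characters is unramified. This follows from Kudla's determination of supercuspidal supports~\cite{kudla}.
\item[(d)] At $v_0$, give the type $\lambda\otimes\chi_-^i$, where $i\in\{0,1\}$, the degree $|\lambda|+i$. In any quotient of the Fock space, the isotypic part of a type of least degree is generated under ${\mathfrak{sp}}(2r)$ by the image of the joint harmonics of that type~\cite{howe}. These harmonics vanish unless $i$ plus the number of rows of $\lambda$ is at most~$r$ (see~\cite{paul}). The same holds at the other real places, without the factor~$\OO(1)$.
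\end{enumerate}

The group $H(\A)$ has automorphic characters
\begin{equation}\label{characters}
\xi=(\chi\circ\mathrm{spin})\prod_{v\in P}\det{}_v,
\end{equation}
where $\mathrm{spin}$ is the spinor norm, $\chi$ is a quadratic Hecke character, and $P$ is a finite set of places of even cardinality.

\begin{lemma}\label{twist}
There is a character $\xi$ of the form {\rm(\ref{characters})} such that $\sigma'=\sigma\otimes\xi$ has the following properties. Its component at $v_0$ is $\rho\otimes\chi_+$, with $r(\sigma'_{v_0})=k+1$. It is trivial at the other real places. Finally, $r(\sigma'_v)\leq k+1$ for every~$v$.
\end{lemma}
\begin{proof}
By~(\ref{types}), the type of least degree in $\rho\otimes\chi_+$ is $(1^{k+1})\otimes1$. Its twist by $\det=\chi_+\chi_-$ is $\rho\otimes\chi_-$, in which all types have degree at least $k+1$, with equality for $(1^k)\otimes\chi_-$. By~(d), neither representation lifts for $r\leq k$. By~(a), both lift for $r=k+1$.

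Choose a finite place $w$ at which $V$ is split and $\sigma$ is unramified. Choose $\chi$ to be ramified at~$w$. Since the sign of the spinor norm on $\OO(d,1)$ is~$\chi_-$, we can also prescribe $\chi_{v_0}$ so that twisting $\sigma_{v_0}$ by $\chi_{v_0}\circ\mathrm{spin}$ gives $\rho\otimes\chi_+$ up to the determinant. The inducing characters of the twisted representation at $w$ are all ramified, and a further twist by the determinant does not change them. By (c) and~(a), both of these representations of $H(F_w)$ lift for $r=k+1$.

Now put into $P$ those real places at which a twist by the determinant is needed to give the stated component. The trivial representation lifts for every~$r$. Put into $P$ also those finite places at which $\sigma\otimes(\chi\circ\mathrm{spin})$ fails to lift for $r=k+1$. There are finitely many of these by~(b), and the determinant repairs them by~(a). Lastly, include $w$ or not so as to make the cardinality of $P$ even.
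\end{proof}

\subsection{The global lift}
\begin{proof}[Proof of Proposition~\ref{periods}]
Suppose that all periods of $\beta$ vanish. This property is preserved by the action of $L_\infty\times H(\A_f)$, by complex conjugation, and by multiplication by locally constant functions. The type $\Lambda^k$ of $\SO(d)$ occurs once in~$\rho$, so every harmonic $k$-form attached to $\sigma$ is a linear combination of translates of $\beta$ by $L_\infty\times H(\A_f)$. It follows that all harmonic $k$-forms attached to the representation $\sigma'$ of Lemma~\ref{twist}, and their conjugates, have vanishing periods.

Put $r=k+1$. We use the following case of the theorem of Gan, Qiu, and Takeda~\cite[Theorems~1.2 and~1.3]{gqt}. Suppose that a cuspidal representation of an orthogonal group in $2r$ variables has zero global theta lift to $\Sp(2j)$ for $j<r$, and that all its local lifts to $\Sp(2r)$ are non-zero. Then its complete standard $L$-function is holomorphic at~$1$, and its global lift to $\Sp(2r)$ is non-zero if the value there is non-zero. Lemma~\ref{twist} supplies both hypotheses for~$\sigma'$, the first because of the place~$v_0$. The partial $L$-function of $\sigma'$ is $L^S(s,\sigma\times\chi)$, and local $L$-factors have no zeros. By Lemma~\ref{nonvanishing}, the global lift of $\sigma'$ is non-zero.

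We may therefore fix a finite Schwartz function $\varphi_f$ and a vector in the finite part of $\sigma'$ for which the theta integral
\[(\varphi_\infty,f)\longmapsto\int_{[H]}\theta(\,\cdot\,,h;\varphi_\infty\otimes\varphi_f)\,\overline{f(h)}\,dh\]
is a non-zero pairing of the archimedean Fock space with~$\sigma'_\infty$. The quotient of the Fock space by the kernel of this pairing is a multiple of~$\sigma'_\infty$. By~(d), the pairing is non-zero on the joint harmonics of type $(1^r)\otimes1$ at $v_0$ and of trivial type at the other real places. At $v_0$, these are spanned by the $r\times r$ minors $\varphi_I$ of the $d\times r$ matrix of Fock variables belonging to the positive part of~$V$. At the other real places they are the Gaussians.

The $\varphi_I$ are, up to a common constant, the components of the Kudla--Millson $r$-form~\cite{km}. Let $f_I$ be the matching basis of the type $(1^r)\otimes1$ in~$\sigma'_\infty$, tensored with our fixed finite vector. By Schur's lemma, the pairing of $\varphi_I$ with $f_J$ is $\delta_{IJ}$ times a fixed non-zero automorphic form. As $r+k=d$, the $f_I$ are the components of $*\eta$ for a harmonic $k$-form $\eta$ attached to~$\sigma'$. Summing over~$I$, we conclude that
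\[\int_{[H]/L_\infty^0L}\theta_{\mathrm{KM}}(\,\cdot\,;\varphi_f)\wedge\bar\eta\neq0,\]
where $\theta_{\mathrm{KM}}$ is the Kudla--Millson theta series.

The main theorem of~\cite{km} computes the Fourier expansion of this integral, and of its translates by $\Sp(2r,\A_f)$, which merely change~$\varphi_f$. In signature $(d,1)$ only totally positive definite matrices contribute. The coefficient of such a matrix is a linear combination of the periods of $\bar\eta$ over the cycles orthogonal to the $r$-tuples in $V$ having that Gram matrix. These are closed oriented totally geodesic cycles of dimension $d-r=k$. Every coefficient therefore vanishes, which is a contradiction.
\end{proof}

\section{Proof of the main theorem}
Let ${\mathcal N}$ be the space of primitive harmonic $k$-forms for $G$ whose periods over all real $k$-cycles vanish. By the Lefschetz decomposition, followed by lifting and extension by zero, it suffices to prove that ${\mathcal N}=0$. Suppose otherwise. As ${\mathcal N}$ is stable under $G(\A_f)$, it contains an irreducible submodule. This is isomorphic to the finite part of an automorphic representation contributing a primitive harmonic $k$-form. Take $\alpha\neq0$ in this submodule, so that $\hat\alpha\neq0$ by Lemma~\ref{isotropic}. By Proposition~\ref{tempered}, there is a suitable prime $\ell$ such that $\hat\alpha$ is spherical for $H_\ell$ and generates a tempered representation of it. Let $\Sigma$ be the set of places over~$\ell$.

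Among the characters of ${\mathcal H}$ that come from unitary representations, the tempered ones and those that are not moderate form disjoint compact sets. By the Stone--Weierstrass theorem, there is $T\in{\mathcal H}$ whose eigenvalues have modulus at most $1/(2\sqrt C)$ on the first set and at least $1$ on the second. In particular,
\[C\|T\hat\alpha\|^2\leq\tfrac14\|\hat\alpha\|^2.\]

For $g\in G^\Sigma$, the periods of $\beta_g$ over totally geodesic $k$-cycles are periods of $\alpha$ over real $k$-cycles, and so they vanish. The same is true of its harmonic part $\beta_g^0$, and hence of each ${\mathcal H}$-eigencomponent of~$\beta_g^0$. By Proposition~\ref{periods}, none of the characters occurring in $\beta_g^0$ is moderate. As $T$ commutes with the Laplacian, we obtain
\[\|\hat\beta_g^0\|\leq\|T\hat\beta_g^0\|\leq\|T\hat\beta_g\|.\]
Proposition~\ref{survival} now gives $\|\hat\alpha\|^2\leq\frac14\|\hat\alpha\|^2$. This contradiction proves Theorem~\ref{main}.

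\end{document}
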